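# No glassy phase in the asymmetric Sherrington–Kirkpatrick model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for $N$ Ising spins with independent, non-symmetric couplings. At every positive temperature and in every external field, we prove that the local magnetizations forget every initial state, including states chosen with knowledge of the couplings, in a time independent of $N$. We find the exact exponential rate. We also identify the non-equilibrium steady state: its overlap concentrates, and its single-site statistics are given by stationary dynamical mean-field theory.

## 1. The problem and the results

Let $(J_{ij})_{i,j\ge1}$ be i.i.d. with mean $0$, variance $1$ and finite fourth moment. Let $A=A_N$ be the $N\times N$ matrix with zero diagonal and off-diagonal entries $J_{ij}/\sqrt N$. Fix a $C^2$ function $\varphi:\mathbb R\to(-1,1)$ with $\varphi',\varphi''$ bounded.

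In the Markov chain $X(t)\in\{\pm1\}^N$, each spin $i$ is replaced at rate one by a random sign of mean $\varphi((AX)_i)$. Glauber dynamics at inverse temperature $\beta<\infty$ in the field $\theta$ is the case $\varphi(h)=\tanh(\beta(h+\theta))$. The chain has a unique stationary law $\pi_N$, whose mean vector we call $m_N$. It is in general not reversible, and no usable formula for $\pi_N$ is known. We write $\langle u,v\rangle=N^{-1}\sum_iu_iv_i$ and $\|u\|^2=\langle u,u\rangle$.

Hertz, Grinstein and Solla [1] and Crisanti and Sompolinsky [2] predicted that asymmetry destroys the spin-glass phase. The system should forget its initial state in a time of order one and reach the steady state of dynamical mean-field theory; see also [3]. The mean-field derivation sends $N\to\infty$ first, from a state independent of $J$. It therefore neither identifies $\pi_N$ nor excludes traps with exponentially small basins. For symmetric couplings at low temperature, traps exist and mixing is exponentially slow [4].

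### Previous results

Ben Arous and Guionnet [5] and Guionnet [6] proved the mean-field limit for soft spins, and Grunwald [7] proved it for Glauber dynamics. Cabana and Touboul [8] treated spatially extended neural networks. MacLaurin [9] studied replicated Glauber dynamics, and [10] allows certain disorder-dependent initial conditions. Universality in the law of the couplings is due to Dembo, Lubetzky and Zeitouni [11] and, for nonlinear interactions, to Touboul [12]. Arnese and Hu [13] obtained rates in $N$, and note that their constants preclude uniform-in-time results.

These limit theorems concern a fixed time interval. To my knowledge, neither worst-case relaxation nor the limit of $\pi_N$ was known at low temperature.

### New results

Throughout, $\xi$ is a standard Gaussian. Let $a_k$ be the coefficients of $\varphi$ in the orthonormal Hermite basis, and put
$$f(c)=\sum_{k\ge0}a_k^2c^k=\mathbb E\,\varphi(\xi)\varphi(\xi'),$$
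where $\xi,\xi'$ are jointly Gaussian, standard, with correlation $c$. Then $f\in C^2[-1,1]$, $f$ is convex on $[0,1]$, and $f(1)<1$. So $f$ has a unique fixed point $q\in[0,1)$, we have $f(c)<c$ on $(q,1]$, and
$$f'(q)\le\kappa:=\frac{f(1)-q}{1-q}<1 .$$
Set $\lambda_*=1-\sqrt{f'(q)}>0$ and
$$d_N(t)=\max_{x\in\{\pm1\}^N}\|\mathbb E_xX(t)-m_N\| .$$
Here $J$ is held fixed in the expectation. By the Markov property, $d_N$ is nonincreasing.

**Theorem 1.** For each $\varepsilon>0$ there are $c,C\in(0,\infty)$, depending only on $\varphi$ and $\varepsilon$, such that almost surely, for all $t\ge0$,
$$c\,e^{-(\lambda_*+\varepsilon)t}\le\liminf_{N\to\infty} d_N(t)\le\limsup_{N\to\infty} d_N(t)\le C\,e^{-(\lambda_*-\varepsilon)t}.$$

For Glauber dynamics in zero field, $q=0$ and $\lambda_*=1-\mathbb E[\xi\tanh\beta\xi]>1-\sqrt{2/\pi}$ for every $\beta$.

A spin is *driven by* a process $h$ if it is resampled with mean $\varphi(h(t))$ at the rings of an independent rate-one clock. Define $R_*:[0,\infty)\to(q,1]$ by
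$$\tau=\int_{R_*(\tau)}^1\Big(2\int_q^y(r-f(r))\,dr\Big)^{-1/2}dy .$$
Let $h_*$ be the centered Gaussian process on $\mathbb R$ with covariance $R_*(|t-s|)$, and let $\sigma_*$ be driven by $h_*$ from time $-\infty$. Finally put
$$\Phi(u,r)=\mathbb E\,\varphi(u+\sqrt{1-r}\,\xi),\qquad 0\le r\le1.$$

**Theorem 2.** For almost every $J$, the following holds for every sequence $t_N\to\infty$. Let $X,X'$ be independent chains with arbitrary initial laws. These laws may depend on $J$, and may equal $\pi_N$.

(a) $\langle X(t_N),X'(t_N)\rangle\to q$ in probability.

(b) For any $s_1,\dots,s_k\ge0$, the empirical law over $i$ of $\big(X_i(t_N+s_j),(AX(t_N+s_j))_i\big)_{j\le k}$ converges in probability to the law of $(\sigma_*(s_j),h_*(s_j))_{j\le k}$. In particular, $\langle X(t_N),X(t_N+\tau)\rangle\to R_*(\tau)$.

(c) $\|m_N-\Phi(Am_N,q)\|\to0$, and the empirical law of $Am_N$ tends to $\mathcal N(0,q)$.

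Thus the limits $t\to\infty$ and $N\to\infty$ commute for these observables. There is no aging and no de Almeida–Thouless transition. Part (c) proves the mean-field equations of Mézard and Sakellariou [14] for the true steady state.

The theorems concern macroscopic observables at positive temperature. They do not bound the total-variation mixing time, and the constant $C$ is not explicit.

### Method

The key idea of [8], which goes back to [5], is to average the Girsanov density over the rows of $J$ and then freeze the covariance. The cost of an empirical law becomes its relative entropy with respect to one unit in a Gaussian field with the same covariance.

We use this as a counting tool. Choosing the worst initial state costs at most $\log2$ per site, whatever the time horizon and the number of replicas. This forces the chain to follow a deterministic flow (§4), whose orbits nearly return to earlier positions (§5, §7). We then resample the spins at a point of near return. Their means can be read off from their future fields, and this reduces the cost from $\log 2$ to nearly zero (§7). Orbits of nearly zero cost contract (§6).

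Using first-moment entropy inequalities for a limit operator is in the spirit of Backhausz and Szegedy [15].

## 2. A large deviation bound for all initial laws

A *test* consists of:

- a finite label set $\mathcal Z$ and maps $e_1,\dots,e_n:\mathcal Z\to\{\pm1\}$;
- an integer $T$ and rational times $t_1,\dots,t_k\in[0,T]$;
- a bounded Lipschitz function $F$ on $\mathcal Z\times(\{\pm1\}\times\mathbb R)^{nk}$.

We take $F$ from a countable class rich enough for the Donsker–Varadhan formula $\mathrm{KL}(P|P')=\sup_F\{E_PF-\log E_{P'}e^F\}$. There are then countably many tests.

Given a law $\nu$ on $\mathcal Z^N$, draw $z\sim\nu$ and run conditionally independent chains $X^1,\dots,X^n$ with $X_i^a(0)=e_a(z_i)$. Put $h_i^a=(AX^a)_i$ and
$$F_N=\frac1N\sum_iF\big(z_i,(X_i^a(t_j),h_i^a(t_j))_{a,j}\big),\qquad R^N((a,s),(b,t))=\langle X^a(s),X^b(t)\rangle .$$

For a correlation kernel $R$, let $\mathsf Q_R$ be the law of the following single-site model. The label $z$ is uniform on $\mathcal Z$. The family $(h^a)_a$ is independent of $z$ and centered Gaussian with covariance $R$. The spins $\sigma^a$ are conditionally independent, and $\sigma^a$ is driven by $h^a$ from $e_a(z)$. Let $\Lambda(R)=\log E_{\mathsf Q_R}e^F$, and consider the inequality
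$$F_N\le\Lambda(R^N)+\log|\mathcal Z|+N^{-1}\log\nu(z)+\varepsilon.\tag{1}$$

Call a sequence of matrices $A_N$, indexed by an infinite set of integers, *good* if $\|A_N\|\le3$ and, for each test and each rational $\varepsilon>0$, the probability that (1) fails tends to $0$ uniformly in $\nu$.

**Proposition 3.** Almost surely, $(A_N)$ is good after finitely many terms are removed.

*Proof.* Under our assumptions $\|(J_{ij})_{i,j\le N}\|/\sqrt N\to2$ almost surely [16], and $\max_{i\le N}|J_{ii}|/\sqrt N\to0$. This gives the norm bound.

Fix a test and $\varepsilon$. The *record* $\omega$ of a site consists of its label and its updates $(a,\tau,\varsigma)$, where $a$ is the chain, $\tau\le T$ the time and $\varsigma$ the outcome. Let $|\omega|$ be the number of updates. Let $\mathsf P$ be the law of a record with uniform label, Poisson clocks and fair outcomes. For uniform $\nu$, the law of the $N$ records given $J$ has density $\prod_i\mathcal L(\omega_i,h_i)$ with respect to $\mathsf P^{\otimes N}$, where
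$$\mathcal L(\omega,h)=\prod_{(a,\tau,\varsigma)\in\omega}\big(1+\varsigma\,\varphi(h^a(\tau))\big).$$

Let $u(\omega,R)$ be the mean of $(\mathcal Le^F)(\omega,h)$ when $h$ is Gaussian with covariance $R$. Then $e^{\Lambda(R)}=\int u(\omega,R)\,d\mathsf P$. Fix $\alpha>0$ and choose $\ell$ such that
$$r(\omega)=2^{|\omega|}e^{\|F\|_\infty}\mathbf 1_{|\omega|>\ell}$$
has $\mathsf P$-integral at most $\alpha$. If $|\omega|>\ell$ then $0\le\mathcal Le^F\le r(\omega)$. Otherwise $\mathcal Le^F$ is one of finitely many bounded Lipschitz functions of at most $\ell+nk$ values of $h$. This has two consequences.

1. There is $\delta>0$, with $1/\delta$ an integer, such that $\sup|R-R'|\le17\delta$ implies $|u(\omega,R)-u(\omega,R')|\le\alpha+r(\omega)$. In particular, $\Lambda$ is uniformly continuous in the supremum norm.
2. For large $N$ and all fixed records, $\mathbb E_J(\mathcal Le^F)(\omega_i,h_i)\le u(\omega_i,R^N)+\alpha+r(\omega_i)$. Indeed, the relevant values of $h_i$ form a vector $N^{-1/2}\sum_{j\ne i}J_{ij}\epsilon_j$, where the $\epsilon_j$ are sign vectors of bounded dimension. The Lindeberg–Feller theorem applies uniformly in these signs.

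Let $\mathcal G_{\delta,T}$ be the event that each chain has at most $2\delta N$ updates in each interval $[j\delta,(j+1)\delta]\subset[0,T]$. Its probability tends to $1$ and depends on neither $J$ nor $\nu$. On this event, rounding both times down to the grid changes $R^N$ by at most $8\delta$. The possible kernels therefore fall into at most $M$ classes of diameter at most $17\delta$, with $M$ independent of $N$.

Put $W_N=\mathbb E_{\rm unif}\big[\mathbf 1_{\mathcal G_{\delta,T}}e^{N(F_N-\Lambda(R^N))}\big]$, a function of $J$. Take a class with representative $R$. The rows of $J$ are independent, so for records in this class
$$\mathbb E_J\prod_i(\mathcal Le^F)(\omega_i,h_i)\le\prod_i\big(u(\omega_i,R)+2\alpha+2r(\omega_i)\big).$$
The right side has $\mathsf P^{\otimes N}$-integral at most $(e^{\Lambda(R)}+4\alpha)^N$. On the class we also have $e^{\Lambda(R^N)}\ge e^{\Lambda(R)}-2\alpha$. Since $\Lambda\ge-\|F\|_\infty$, a small enough $\alpha$ gives $\mathbb E_JW_N\le Me^{\varepsilon N/2}$. Hence $e^{-\varepsilon N}W_N\to0$ almost surely.

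For any $\nu$, apply Markov's inequality given $z$. The probability that $\mathcal G_{\delta,T}$ holds and (1) fails is at most
$$\sum_{z:\,\nu(z)>0}\nu(z)\,\frac{e^{-\varepsilon N}}{|\mathcal Z|^N\nu(z)}\,\mathbb E_z\big[\mathbf 1_{\mathcal G_{\delta,T}}e^{N(F_N-\Lambda(R^N))}\big]\le e^{-\varepsilon N}W_N.\qquad\square$$

From now on we use only that the sequence is good.

## 3. Passing to the limit

Fix a good sequence and a nonprincipal ultrafilter $\mathcal U$ on its index set. Let $(\Omega,\mu)$ be the ultraproduct of the sets $\{1,\dots,N\}$ with their uniform measures [17]. We use two standard facts.

**(U1)** A sequence $w_N\in\mathbb R^N$ with bounded norms defines a random variable $[w_N]\in L^2(\mu)$. This correspondence respects continuous coordinatewise operations, and joint laws are the $\mathcal U$-limits of joint empirical laws. Every random variable with values in a compact set arises from vectors with entries in that set.

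**(U2)** Suppose countably many conditions are imposed on an $N$-dependent object, and each finite subfamily can be met for $\mathcal U$-most $N$. Then there is a single choice that meets each condition for $\mathcal U$-most $N$.

Convergence along every ultrafilter is ordinary convergence.

The formula $A[w_N]=[A_Nw_N]$, for uniformly bounded $w_N$, extends to an operator of norm at most $3$ on $L^2(\mu)$. Let $\mathcal K=\{v\in L^2(\mu):|v|\le1\}$, a weakly compact set. We call its $\{\pm1\}$-valued elements *corners*, and write $\rightharpoonup$ for weak convergence.

Since $\Phi$ is Lipschitz, so is the map $\Psi(v)=\Phi(Av,\|v\|^2)$ of $\mathcal K$ into itself. Let $S_t$ be the flow of $\dot v=-v+\Psi(v)$, so that
$$S_tv=e^{-t}v+\int_0^te^{-(t-s)}\Psi(S_sv)\,ds.\tag{2}$$
The same formulas define a flow on $[-1,1]^N$. Euler's scheme converges uniformly in $N$, so $S_t[v_N]=[S_tv_N]$. Along an orbit,
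$$\tfrac{d}{dt}\|v\|^2=-\|v\|^2+\|\Psi(v)\|^2-\|\dot v\|^2.\tag{3}$$

Now draw $z_N\sim\nu_N$ and run countably many chains $X_N^a$ as in §2. Call a sequence of outcomes *typical* if each instance of (1), and each event $\mathcal G_{\delta,T}$ for finitely many of the chains, holds for $\mathcal U$-most $N$. Typical outcomes exist by (U2). We may also require any countable family of further events whose probabilities tend to $1$.

For a typical outcome put
$$z=[z_N],\qquad X^a(t)=[X^a_N(t)],\qquad\Sigma=-\lim_{\mathcal U}N^{-1}\log\nu_N(z_N).$$
The events $\mathcal G_{\delta,T}$ give $\|X^a(t)-X^a(s)\|^2\le8|t-s|$. They also show that $R^N$ converges locally uniformly to $R=\langle X^a(s),X^b(t)\rangle$. Let $Y=\big(z,(X^a(t),AX^a(t))_{a\ge1,\,t\in\mathbb Q_+}\big)$. Passing to the limit in (1) and taking the supremum over tests gives
$$\mathrm{KL}\big(\mathrm{Law}_\mu(Y)\,\big|\,\mathsf Q_R\big)\le\log|\mathcal Z|-\Sigma.\tag{4}$$

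## 4. The chain follows the flow

**Proposition 4.** Let $x=[x_N]$ be a corner and $v(t)=S_tx$. Let $B_N$ be sets of paths with $\lim_{\mathcal U}\mathbb P_{x_N}(B_N)>0$. There are limit paths $X^a=[X_N^a]$, each with $X_N^a\in B_N$ for $\mathcal U$-most $N$, such that as $a\to\infty$:

(i) $X^a(t)\rightharpoonup v(t)$ for every $t$;

(ii) $(X^a,AX^a)$ converges in finite-dimensional distributions to $(\sigma,Av+g)$. Here $g$ is a centered Gaussian process independent of all variables on $\Omega$, the spin $\sigma$ is driven by $Av+g$ from $x$, and
$$\mathbb E\,g(s)g(t)=\mathbb E\,\sigma(s)\sigma(t)-\langle v(s),v(t)\rangle.$$

*Proof.* Take $\mathcal Z=\{\pm1\}$ and $\nu_N=\delta_{x_N}$, and start every chain at $x_N$. For each $n$, the probability that the first $n$ chains lie in $B_N$ has a positive $\mathcal U$-limit. By (U2), there is a typical outcome in which each chain lies in $B_N$ for $\mathcal U$-most $N$. By (4), the law of $Y$ has a density $\rho$ with respect to $\mathsf Q_R$.

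Let $H$ be the closed span of all the $X^a(t)$. Realize $\mathsf Q_R$ with $h^a(t)=G(X^a(t))$, where $G$ is an isonormal Gaussian process on $H$. By linearity and continuity in probability, $(Y,G)$ under $\rho\mathsf Q_R$ has the law of $(Y,A|_H)$ under $\mu$. For the same reason, this identity extends from rational to real times.

By equicontinuity, pass to a subsequence of indices $a$ along which $X^a(t)\rightharpoonup V(t)$ and $\langle X^a(s),X^a(t)\rangle\to\bar R(s,t)$ for all $s,t$. Comparing covariances shows that, under $\mathsf Q_R$, the process $h^a$ converges to $G(V(\cdot))+g$ jointly with any finitely many values of $G$. Here $g$ is an independent Gaussian process with covariance $\bar R(s,t)-\langle V(s),V(t)\rangle$.

Given the clocks and the label, the law of finitely many values of driven spins depends continuously on finitely many field values. So $(\sigma^a,h^a)$ converges, jointly with any finitely many coordinates of $Y$, to $(\sigma,G(V)+g)$, where $\sigma$ is driven by this field with a fresh clock.

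Let $b$ be a bounded measurable function of $Y$. Approximate $\rho b$ in $L^1(\mathsf Q_R)$ by bounded continuous functions of finitely many coordinates. This gives
$$E_\mu[b\,F(X^a,AX^a)]\longrightarrow\mathbb E[b\,F(\sigma,AV+g)]\tag{5}$$
for every bounded continuous $F$ depending on finitely many times.

Take $F=\sigma(t)$. Since $V(t)$ is $Y$-measurable and $\mathbb Eg(s)^2=1-\|V(s)\|^2$, we get
$$V(t)=\mathbb E[\sigma(t)\mid Y]=e^{-t}x+\int_0^te^{-(t-s)}\Psi(V(s))\,ds.$$
Uniqueness in (2) gives $V=v$, which is (i). Taking $b=1$ in (5) gives (ii). $\square$

**Corollary 5.** For each $t$, as $N\to\infty$,
$$\max_{x\in\{\pm1\}^N}\ \sup_{w\in[-1,1]^N}\mathbb E_x|\langle X(t)-S_tx,w\rangle|\to0,\qquad\max_x\|\mathbb E_xX(t)-S_tx\|\to0 .$$

*Proof.* If the first claim fails, there are $\mathcal U$, $x_N$, $w_N$ and $\varepsilon>0$ such that $B_N=\{|\langle X(t)-S_tx_N,w_N\rangle|\ge\varepsilon\}$ has positive limiting probability. This contradicts Proposition 4(i). For the second claim take $w=(\mathbb E_xX(t)-S_tx)/2$. $\square$

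For a closed separable subspace $H\subset L^2(\mu)$, let $\mathcal F_H$ be the $\sigma$-field generated by $\{Aw:w\in H\}$, and put
$$D(H)=\sup_{k;\ w_1,\dots,w_k\in H}\mathrm{KL}\Big(\mathrm{Law}(Aw_1,\dots,Aw_k)\,\Big|\,\mathcal N\big(0,(\langle w_i,w_j\rangle)_{i,j}\big)\Big).$$
By data processing and lower semicontinuity, the $w_j$ may be restricted to any set with dense span in $H$. We write $\mathrm{Ent}$ for Shannon entropy under $\mu$.

**Proposition 6 (counting inequality).** Draw $z_N\sim\nu_N$ and fix maps $e_1,\dots,e_n:\mathcal Z\to\{\pm1\}$. Let $H$ be the closed span of the orbits $S_te_a(z)$, $t\ge0$, $a\le n$. After imposing countably many events of probability tending to $1$, we have
$$D(H)\le\mathrm{Ent}(z\mid\mathcal F_H)-\Sigma.$$

*Proof.* Run infinitely many chains $X^{a,j}$, $j\ge1$, from each $e_a(z_N)$, and take a typical outcome. By Corollary 5, applied to one chain conditionally on another, we may require that the vectors $X^{a,j}(t)-S_te_a(z)$, $j\ge1$, are orthogonal for each $a$ and each rational $t$. Averaging over $j$ shows that $H$ lies in the closed span of the $X^{a,j}(t)$.

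Take $w_1,\dots,w_k\in H$. Let $u=(Aw_j)_{j\le k}$, and let $\gamma$ be the corresponding Gaussian law. By (4), data processing and lower semicontinuity,
$$\log|\mathcal Z|-\Sigma\ge\mathrm{KL}(\mathrm{Law}(z,u)\,|\,\mathrm{unif}\otimes\gamma)=\mathrm{KL}(\mathrm{Law}(u)\,|\,\gamma)+\log|\mathcal Z|-\mathrm{Ent}(z\mid u).$$
Let the $w_j$ exhaust a dense sequence in $H$, and use martingale convergence. $\square$

**Lemma 7 (resampling).** Let $w,\tilde w\in\mathcal K$ take finitely many values. There are corners $y_a,\tilde y_a$, $a\ge1$, conditionally independent given $(w,\tilde w)$ and with conditional means $w,\tilde w$, such that:

(i) the closed span $H$ of all their orbits has $D(H)<\infty$;

(ii) the closed span $H_a$ of the orbits of $y_a$ and $\tilde y_a$ satisfies
$$D(H_a)\le\mathrm{Ent}(y_a,\tilde y_a\mid\mathcal F_{H_a})-\mathrm{Ent}(y_a\mid w)-\mathrm{Ent}(\tilde y_a\mid\tilde w).$$

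Moreover, $y_a\rightharpoonup w$ and $\tilde y_a\rightharpoonup\tilde w$.

*Proof.* Lift $w,\tilde w$ to vectors with the same finite ranges, and draw independent signs with these means. By the law of large numbers we may require the stated joint law. By (U2) we may apply Proposition 6 to countably many labels at once.

For $z=(y_a,\tilde y_a)$ we have $\Sigma=\Sigma_1:=\mathrm{Ent}(y_a|w)+\mathrm{Ent}(\tilde y_a|\tilde w)$, which gives (ii).

For $z=(w,\tilde w,(y_a,\tilde y_a)_{a\le n})$ we have $\Sigma=n\Sigma_1$ and $\mathrm{Ent}(z)=\mathrm{Ent}(w,\tilde w)+n\Sigma_1$. Letting $n\to\infty$ gives $D(H)\le\mathrm{Ent}(w,\tilde w)$.

Finally, the vectors $y_a-w$ are bounded and orthogonal, and so are the vectors $\tilde y_a-\tilde w$. $\square$

## 5. Finite entropy gives compactness

Put $c_0=\frac12\min_{|y|\le5}(1-\varphi(y)^2)>0$.

**Lemma 8.** Suppose $D(H)<\infty$, the orbits of $w_n\in\mathcal K$ lie in $H$, and $w_n\rightharpoonup w$. Then for all $t\ge0$,
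$$S_tw_n\rightharpoonup S_tw,\qquad\limsup_n\|S_tw_n-S_tw\|^2\le e^{-c_0t}.$$

*Proof.* First consider $v_n\in H\cap\mathcal K$ with $v_n\rightharpoonup v$ and $\|v_n-v\|^2\to d$. Then $\|v_n\|^2\to\|v\|^2+d$, so $d\le\Delta:=1-\|v\|^2$.

Since $D(H)<\infty$, the law of $A|_H$ has a density with respect to the isonormal law. The approximation used for (5) gives
$$E_\mu[b\,F(Av_n)]\to\mathbb E[b\,F(Av+\sqrt d\,\xi)]$$
for bounded $\mathcal F_H$-measurable $b$ and bounded continuous $F$, with $\xi$ independent. Apply this to $F=\Phi(\cdot,\|v\|^2+d)$ and to $F^2$. Since $\mathbb E_\xi F(u+\sqrt d\,\xi)=\Phi(u,\|v\|^2)$, we obtain
$$\Psi(v_n)\rightharpoonup\Psi(v),\qquad\|\Psi(v_n)-\Psi(v)\|^2\to E_\mu\mathrm{Var}_\xi\,F(Av+\sqrt d\,\xi).\tag{6}$$

Suppose $\Delta>0$. Then $F(u+\sqrt d\,\xi)=\mathbb E[\varphi(u+\sqrt\Delta\,\xi')\mid\xi]$, where $\xi,\xi'$ have correlation $\sqrt{d/\Delta}$. By the Hermite expansion, its variance is at most $(d/\Delta)\mathrm{Var}\,\varphi(u+\sqrt\Delta\,\xi')$. The variable $Av+\sqrt\Delta\,\xi'$ has second moment at most $9$, so it lies in $[-5,5]$ with probability at least $1/2$. Hence
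$$\lim_n\|\Psi(v_n)-\Psi(v)\|^2\le\frac d\Delta\big(1-c_0-\|\Psi(v)\|^2\big).\tag{7}$$

Orbits are $2$-Lipschitz in time. So every subsequence has a further subsequence along which $S_tw_n\rightharpoonup v(t)$ and $\|S_tw_n-v(t)\|^2\to d(t)$ for all $t$, with $d$ Lipschitz. By (6) we can pass to the limit in (2), so $v(t)=S_tw$.

For any two orbits, $\frac d{dt}\|v_n-v\|^2\le-\|v_n-v\|^2+\|\Psi(v_n)-\Psi(v)\|^2$. Let $\Delta(t)=1-\|v(t)\|^2$, which is positive for $t>0$ because $|\varphi|<1$. Integrate the last inequality and use (7). Together with (3), this gives, almost everywhere,
$$\dot d\le-d+\frac d\Delta\big(1-c_0-\|\Psi(v)\|^2\big),\qquad\dot\Delta\ge-\Delta+1-\|\Psi(v)\|^2 .$$
Therefore $\frac d{dt}(d/\Delta)\le-c_0d/\Delta^2\le-c_0\,d/\Delta$. Since $d\le\Delta\le1$, we conclude that $d(t)\le e^{-c_0t}$. $\square$

## 6. Nearly Gaussian orbits contract

We need three observations.

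First, if $G$ is isonormal and $\|v\|,\|w\|\le1$, then
$$\mathbb E\,\Phi(G(v),\|v\|^2)\,\Phi(G(w),\|w\|^2)=f(\langle v,w\rangle).\tag{8}$$

Second, suppose $\mathrm{KL}(P|P')\le\eta\le1$ and $|F|\le1+\xi^2$, where $\xi$ is standard Gaussian under $P'$. Then
$$|E_PF-E_{P'}F|=O(\sqrt\eta).\tag{9}$$
Indeed, $\log E_{P'}e^{\alpha(F-E_{P'}F)}=O(\alpha^2)$ for $|\alpha|\le1/8$. Use the entropy inequality with $\alpha=\pm\sqrt\eta/8$.

Third, the only continuous $p:\mathbb R^2\to[-1,1]$ satisfying
$$p(s,t)=\int_0^\infty\!\!\int_0^\infty e^{-r-r'}f\big(p(s-r,t-r')\big)\,dr\,dr'\tag{10}$$
is $p\equiv q$. Indeed, $\sup|p|\le f(\sup|p|)$ forces $|p|\le q$. On $[-q,q]$ we have $|f'|\le f'(q)<1$, so $\sup|p-q|\le f'(q)\sup|p-q|$.

**Lemma 9.** Let $0<\lambda<\lambda_*$. There are $\eta>0$ and $C<\infty$, depending only on $\varphi$ and $\lambda$, with the following property. If two orbits $v,\tilde v$ lie in $H$ and $D(H)\le\eta$, then $\|v(t)-\tilde v(t)\|\le Ce^{-\lambda t}$ for all $t\ge0$.

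*Proof.* Put $p(s,t)=\langle v(s),v(t)\rangle$. By (2), (8) and (9),
$$p(s,t)=\int_0^s\!\!\int_0^te^{-r-r'}f\big(p(s-r,t-r')\big)\,dr'\,dr+O(\sqrt\eta+e^{-s}+e^{-t}).$$
These kernels are uniformly Lipschitz. As $\eta\to0$ and $t\to\infty$, every locally uniform limit of $p(t+\cdot,t+\cdot)$ solves (10), and so equals $q$. Thus $\|v(t)\|^2\to q$, and $\|v(t+s)-v(t)\|\to0$ for fixed $s$. Since $\dot v$ is uniformly Lipschitz in time, $\|\dot v(t)\|\to0$.

Consequently, for each $\varepsilon>0$ there is $T_0$ such that, for all sufficiently small $\eta$ and all $t\ge T_0$,
$$\big|\|v(t)\|^2-q\big|\le\varepsilon,\qquad\|\dot v(t)\|\le\varepsilon,$$
and likewise for $\tilde v$. The thresholds depend only on $\varphi$ and $\varepsilon$. Below, $t\ge T_0$, and $o(1)$ tends to $0$ with $\varepsilon$ and $\eta$, uniformly in $t$ and in the orbits.

Put $\delta=v-\tilde v$, $\psi=\Psi(v)-\Psi(\tilde v)$, $r=\|v\|^2$, $\tilde r=\|\tilde v\|^2$ and $b=r-\tilde r$. Then $|b|\le2\|\delta\|$, and pointwise $|\psi|=O(|A\delta|+\|\delta\|)$. We may assume $\delta\ne0$. Under the Gaussian reference law, $A\delta/\|\delta\|$ is standard Gaussian. Apply (8) and (9) to $\psi^2/\|\delta\|^2$ and to $\psi\cdot(\Psi(v)+\Psi(\tilde v))/\|\delta\|$. This gives
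$$\|\psi\|^2=f(r)+f(\tilde r)-2f(\langle v,\tilde v\rangle)+o(1)\|\delta\|^2,\tag{11}$$
$$\|\Psi(v)\|^2-\|\Psi(\tilde v)\|^2=f(r)-f(\tilde r)+o(1)\|\delta\|.\tag{12}$$

Let $\bar r=(r+\tilde r)/2$. Then $\langle v,\tilde v\rangle=\bar r-\|\delta\|^2/2\in[-\bar r,\bar r]$. So the main term in (11) is at most $f'(\bar r)\|\delta\|^2+K_1^2b^2$, where $K_1^2=f''(1)/4$. Hence
$$\tfrac d{dt}\|\delta\|\le-\|\delta\|+\|\psi\|\le-(\lambda_*-o(1))\|\delta\|+K_1|b|.$$
Next, $\big|\|\dot v\|^2-\|\dot{\tilde v}\|^2\big|\le2\varepsilon\|\dot\delta\|=o(1)\|\delta\|$. So (3) and (12) give
$$\dot b=-(1-f'(q))\,b+o(1)\|\delta\|.$$
Note that $1-f'(q)\ge\lambda_*$. Put $K_2=K_1/(\lambda_*-\lambda)$. For $\varepsilon,\eta$ small enough, the function $W=\|\delta\|+K_2|b|$ satisfies $\dot W\le-\lambda W$ almost everywhere on $[T_0,\infty)$. Since $W\le2+K_2$ at all times, the lemma follows. $\square$

## 7. All orbits contract

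**Proposition 10.** Let $0<\lambda<\lambda_*$. There is $C=C(\varphi,\lambda)$ such that all corners $x,\tilde x$ satisfy $\|S_tx-S_t\tilde x\|\le Ce^{-\lambda t}$ for all $t\ge0$.

*Proof.* Take $\eta$ from Lemma 9. Choose $0<\varepsilon\le1/16$ with $12\sqrt\varepsilon\le\eta$, and choose $L_0$ with $e^{-c_0L_0/2}\le\varepsilon$. A *return* is a pair of integers $t_1\ge0$, $L\ge L_0$ such that
$$\max\big(\|S_{t_1+L}x-S_{t_1}x\|,\ \|S_{t_1+L}\tilde x-S_{t_1}\tilde x\|\big)\le\varepsilon.\tag{13}$$

*Step 1: returns exist.* Apply Proposition 6 with $z=(x,\tilde x)$ and $\nu_N$ a point mass. The two orbits span a space with $D\le\log4$. Choose integers $n_j\to\infty$ such that $S_{n_j}x\rightharpoonup u$ and $S_{n_j}\tilde x\rightharpoonup\tilde u$. By Lemma 8, for a large fixed integer $\ell$ and all large $j$,
$$\|S_{n_j+\ell}x-S_\ell u\|<\varepsilon/4,\qquad\|S_{n_j+\ell}\tilde x-S_\ell\tilde u\|<\varepsilon/4.$$
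Two such times, far apart, give a return for which the left side of (13) is below $\varepsilon/2$.

*Step 2: there is always a return with $t_1+L\le M$, where $M=M(\varphi,\lambda)$.* Otherwise, for each $M$, some good sequence, ultrafilter and pair of corners have no such return. This amounts to finitely many strict inequalities, so it also holds in the corresponding finite systems for $\mathcal U$-most $N$.

Enumerate the countably many failure probabilities in the definition of goodness. Pick one such $N=N_M>N_{M-1}$ for which the first $M$ of them are below $1/M$. The selected matrices form a good sequence. For its limiting pair of corners, the left side of (13) is at least $\varepsilon$ for all $t_1$ and $L$. This contradicts Step 1.

*Step 3: resample at the return.* Let $w,\tilde w\in\mathcal K$ be finite-valued, and so close to $S_{t_1}x,S_{t_1}\tilde x$ that $\|S_Lw-w\|<2\varepsilon$ and $\|S_L\tilde w-\tilde w\|<2\varepsilon$. Take $y_a,\tilde y_a$ from Lemma 7. By Lemma 7(i) and Lemma 8, $\|S_Ly_a-w\|\le3\varepsilon$ for large $a$.

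By (2), the variable
$$\zeta=S_Ly_a-e^{-L}y_a=\int_0^Le^{-(L-s)}\Psi(S_sy_a)\,ds$$
is $\mathcal F_{H_a}$-measurable. It satisfies $|\zeta|\le1$ and $\|\zeta-w\|\le4\varepsilon$. Thus the future fields predict $y_a$ almost as well as $w$ does.

To quantify this, put $\tau=2\sqrt\varepsilon\le1/2$. On $[-1,1]$, the function $s\mapsto\log(1+(1-\tau)s)$ is $1/\tau$-Lipschitz, and $1+(1-\tau)s\ge(1-\tau)(1+s)$. By Gibbs' inequality,
$$\begin{aligned}\mathrm{Ent}(y_a\mid\mathcal F_{H_a})&\le-E_\mu\log\frac{1+(1-\tau)\zeta y_a}2\\&\le-E_\mu\log\frac{1+wy_a}2-\log(1-\tau)+\frac{4\varepsilon}\tau\\&\le\mathrm{Ent}(y_a\mid w)+6\sqrt\varepsilon .\end{aligned}$$
The same bound holds for $\tilde y_a$. By Lemma 7(ii) and subadditivity of entropy, $D(H_a)\le12\sqrt\varepsilon\le\eta$.

Lemma 9 now gives $\|S_ty_a-S_t\tilde y_a\|\le Ce^{-\lambda t}$ for all $t$. By Lemma 8, $S_ty_a-S_t\tilde y_a\rightharpoonup S_tw-S_t\tilde w$, so the limit obeys the same bound. Letting $w\to S_{t_1}x$ and $\tilde w\to S_{t_1}\tilde x$ gives
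$$\|S_{t_1+t}x-S_{t_1+t}\tilde x\|\le Ce^{-\lambda t}.$$
Since $t_1\le M$, the proposition follows. $\square$

## 8. Proofs of the theorems

### Theorem 1

*Upper bound.* The ultrafilter in Proposition 10 is arbitrary, so
$$\limsup_N\max_{x,\tilde x}\|S_tx-S_t\tilde x\|\le Ce^{-\lambda t}.$$
Also $m_N=\sum_{\tilde x}\pi_N(\tilde x)\,\mathbb E_{\tilde x}X(t)$. Corollary 5 therefore gives
$$\limsup_Nd_N(t)=\limsup_N\max_x\|S_tx-m_N\|\le Ce^{-\lambda t}.\tag{14}$$

*Lower bound.* Apply Lemma 7 with $w=\tilde w=0$, and write $y=y_1$, $\tilde y=\tilde y_1$. These are independent fair signs. Part (ii) forces $D(H_1)=0$, and forces $(y,\tilde y)$ to be independent of $\mathcal F_{H_1}$.

Put $p(s,t)=\langle S_sy,S_ty\rangle$ and $\tilde p(s,t)=\langle S_sy,S_t\tilde y\rangle$. By (2) and (8),
$$p=e^{-s-t}+\mathcal Tp,\qquad\tilde p=\mathcal T\tilde p,\qquad\mathcal Tp(s,t):=\int_0^s\!\!\int_0^te^{r+r'-s-t}f(p(r,r'))\,dr'\,dr.$$
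These Volterra equations have unique solutions, so $p$ is also the kernel of $\tilde y$. Picard iteration from $0$ gives $0\le\tilde p\le p$. Limits of translates of $\tilde p$ solve (10), so $\tilde p(s,t)\to q$ as $s,t\to\infty$.

Let $\alpha=\max(0,\sqrt{f'(q)}-\varepsilon/2)$, and choose $T$ such that $f'(\tilde p)\ge\alpha^2$ on $[T,\infty)^2$. The function $E=e^{s+t}(p-\tilde p)$ is at least $1$ everywhere. By convexity of $f$,
$$E(s,t)\ge1+\alpha^2\int_T^s\!\!\int_T^tE\qquad(s,t\ge T).$$
Iterating gives $E(t,t)\ge\sum_k(\alpha(t-T))^{2k}/(k!)^2=e^{2\alpha t-o(t)}$. Finally, by Corollary 5,
$$2\lim_{\mathcal U}d_N(t)\ge\|S_ty-S_t\tilde y\|=e^{-t}\sqrt{2E(t,t)}.$$
The function $E$ depends only on $\varphi$, so the lower bound follows. $\square$

### Theorem 2(c) and (a)

Put $m=[m_N]$. By (14), $S_tx\to m$ for every corner $x$, so $m=\Psi(m)$. Taking $x=y$ as above shows that $m\in H_1$. Since $D(H_1)=0$, we have $Am\sim\mathcal N(0,\|m\|^2)$. Then (8) gives $\|m\|^2=f(\|m\|^2)$, so $\|m\|^2=q$. This holds for every ultrafilter, which proves (c).

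For (a), fix $t$ and condition on the states $x,x'$ of the two chains at time $t_N-t$. Two applications of Corollary 5 show that the overlap at time $t_N$ differs from $\langle S_tx,S_tx'\rangle$ by $o(1)$ in $L^1$, uniformly in $x,x'$. By (14), this quantity is within $2Ce^{-\lambda t}+o(1)$ of $q$. Let $t\to\infty$. $\square$

### Theorem 2(b)

Suppose $\sigma$ is driven from time $-\infty$ by a centered Gaussian process with correlation kernel $R$. Condition on the last updates before $s$ and before $t$. The identity $\mathbb E\sigma(s)\sigma(t)=R(s,t)$ then becomes
$$R(s,t)=e^{-(t-s)}+\int_s^t\!\!\int_{-\infty}^se^{-(t-r)-(s-r')}f(R(r',r))\,dr'\,dr,\qquad s\le t.\tag{15}$$

**Lemma 11.** Equation (15) has exactly one solution with $|R-q|\le1-q$, namely $R(s,t)=R_*(t-s)$.

*Proof.* Put $c=R-q$ and $\hat f(c)=f(q+c)-q$. Then $c$ solves (15) with $f$ replaced by $\hat f$ and the first term multiplied by $1-q$. The function $\hat f$ has nonnegative Taylor coefficients and vanishes at $0$. So $|\hat f(c)|\le\kappa|c|$ for $|c|\le1-q$, and $\hat f$ is nonnegative and nondecreasing on $[0,1-q]$. It follows that $\sup c^-\le\kappa\sup c^-$, so $c\ge0$.

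Monotone iteration from $0$ and from $1-q$ produces a smallest and a largest solution. Both depend only on $\tau=t-s$, so it suffices to identify solutions of this form. They satisfy
$$c(0)=1-q,\qquad c'+c=k,\qquad k(\tau):=\int_0^\infty e^{-r}\hat f(c(\tau+r))\,dr.$$
Thus $\limsup_{\tau\to\infty}c\le\kappa\limsup_{\tau\to\infty}c$, so $c$ and $c'$ tend to $0$. From $k'=k-\hat f(c)$ we get $c''=c-\hat f(c)\ge0$. Hence $c'\le0$, and conservation of energy gives
$$c'=-\Big(2\int_0^c(y-\hat f(y))\,dy\Big)^{1/2}.$$
Since $c(\tau)\ge(1-q)e^{-\tau}>0$, separation of variables gives $c=R_*-q$. $\square$

In particular, $\mathbb E\sigma_*(0)\sigma_*(\tau)=R_*(\tau)$.

Fix $\varepsilon>0$ and a bounded Lipschitz function $F$ of the spin and field at the times $s_1,\dots,s_k$. Let $F_N(t)$ be its empirical average at the times $t+s_j$, and put $F_*=\mathbb EF(\sigma_*,h_*)$. By the Markov property at time $t_N-t$, it suffices to find one $t$ such that
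$$\max_x\mathbb P_x(|F_N(t)-F_*|\ge\varepsilon)\to0 .$$

Suppose this fails for every integer $t=n$. For each $n$, Proposition 4, applied with a suitable ultrafilter, gives a corner $x_n$ and a pair $(\sigma_n,h_n)$ with $h_n(t)=AS_tx_n+g_n(t)$ and
$$\big|\mathbb EF\big(\sigma_n(n+\cdot),h_n(n+\cdot)\big)-F_*\big|\ge\varepsilon.\tag{16}$$

The kernels $\mathbb E\sigma_n(n+s)\sigma_n(n+t)$ are uniformly Lipschitz. Along a subsequence they converge to a kernel $R$ on $\mathbb R^2$. By (14), $\|S_{n+s}x_n-m\|\to0$ for each $s$. So the covariance of $g_n(n+\cdot)$ tends to $R-q$. This kernel is therefore positive semidefinite, and $|R-q|\le1-q$.

In each of these ultraproducts, $Am$ has law $\mathcal N(0,q)$ and is independent of $g_n$. Hence $h_n(n+\cdot)$ converges in finite-dimensional distributions to a centered Gaussian process $h$ with covariance $R$. Conditioning on the clock shows that $\sigma_n(n+\cdot)$ converges jointly with it to the spin driven by $h$ from time $-\infty$.

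The correlation of that spin is $R$, so $R$ solves (15). By Lemma 11 the limit is $(\sigma_*,h_*)$. This contradicts (16). $\square$

### A consequence: entropy production

**Corollary 12.** For $\varphi(h)=\tanh(\beta(h+\theta))$, the stationary entropy production rate per spin converges almost surely to
$$\beta\,\mathbb E\varphi'(\xi)\Big(1-\int_0^\infty e^{-s}R_*(s)\,ds\Big).$$

*Proof.* Write $h=Ax$. Spin $i$ flips at rate $(1-x_i\varphi(h_i))/2$. The logarithm of the ratio of this rate to the reverse rate is $-2\beta x_i(h_i+\theta)$. The entropy production rate per spin is therefore $\beta\,\mathbb E_{\pi_N}\langle\varphi(h)-x,h+\theta\rangle$.

The bound $\|h\|\le3$ gives uniform integrability, so Theorem 2(b) applies. Now use
$$\mathbb E[\sigma_*(0)\mid h_*]=\int_0^\infty e^{-s}\varphi(h_*(-s))\,ds$$
and Gaussian integration by parts. $\square$
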